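\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}

\newcommand{\N}{{\mathbb N}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\Dir}{{\mathcal D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tef}{transcendental entire function}
\newcommand{\sw}{spider's web}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Boundedness of Siegel Discs]{Boundedness of Siegel Discs and \\ Spider's Web Julia Sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

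\begin{abstract}
We prove that, if a \tef\ has finitely many singular values, no finite asymptotic values and bounded local degrees, then all of its Siegel discs of bounded type are bounded, and indeed are quasidiscs. Nothing is assumed about the critical orbits, so the result covers the whole family $a\cos z+b$. It follows from a necessary and sufficient condition for boundedness, which also holds for meromorphic functions. As an application, we obtain a large class of functions with Siegel discs whose Julia sets are locally connected spiders' webs.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

For a \tef\ $f$, we write $f^n$ for the $n$th iterate, $F(f)$ for the \textit{Fatou set}, where the iterates locally form a normal family, and $J(f)=\C\setminus F(f)$ for the \textit{Julia set}. Background can be found in \cite{Ber}. A point $w\in\Ch$ is a \textit{regular value} if it lies in a disc $B$ such that $f$ maps every component of $f^{-1}(B)$ conformally onto $B$. The remaining points are the \textit{singular values}, and they form a compact set $S(f)\subset\Ch$. The Speiser class $\mathcal S$ and the Eremenko--Lyubich class $\mathcal B$ consist of the functions for which $S(f)\cap\C$ is finite and bounded, respectively.

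A connected set is a \textit{\sw}, in the terminology of Rippon and Stallard \cite{RS}, if it contains the boundaries of an increasing sequence of bounded, simply connected domains that exhaust the plane. Osborne \cite{Osb} proved that a locally connected Julia set is always a \sw. So the first obstacle to local connectedness is the possibility of an unbounded Fatou component. For hyperbolic and geometrically finite functions, this possibility is well understood in terms of the singular values \cite{BFR, ARS}. For Siegel discs it is not, even in the most favourable case, when the disc is of \textit{bounded type}. This means that its rotation number has bounded continued fraction coefficients.

For rational maps, Zhang \cite{Zh2} proved that every Siegel disc of bounded type is a quasidisc. For entire functions such a disc can be unbounded, as Herman \cite{Her} showed for the exponential family. Rempe \cite{Rem} proved that a Siegel disc of $f\in\mathcal B$ is bounded if $f$ is a homeomorphism of its boundary. Siegel discs of bounded type have been shown to be bounded quasidiscs by surgery on models adapted to particular families. These include $e^{2\pi i\theta}\sin z$ \cite{Zh1}, the functions $Pe^Q$ with a disc centred at the origin \cite{Zak}, certain maps with at most three singular values \cite{CE} and, very recently, $e^{1-\lambda}ze^z$ \cite{YZZ2}. Yang, Zhang and Zhang ask in \cite{YZZ2} under what conditions a Siegel disc is bounded. Their theorem on local connectedness \cite{YZZ1} has to assume that the discs are bounded quasidiscs, and they describe the verification of this as a challenge in general.

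We say that $f$ has \textit{bounded criticality over} $v$ if $v$ is not an asymptotic value and the local degrees of $f$ at the points of $f^{-1}(v)$ are bounded. Our main result is as follows. Its first hypothesis is automatic for $f\in\mathcal S$.

\begin{theorem}
\label{main}
Let $f$ be a \tef\ such that $S(f)\cap F(f)$ is compact and $S(f)\cap J(f)$ is finite. Suppose that $f$ has bounded criticality over each singular value in $J(f)$ whose orbit is infinite. Then every Siegel disc of $f$ of bounded type is bounded. Moreover, it is a quasidisc, and some disc in its cycle has a critical point on its boundary.
\end{theorem}

The critical orbits here are arbitrary; they may be recurrent or unbounded. As far as we know, the theorem is new already for $a\cos z+b$. It also contains the results on Siegel discs of transcendental functions in \cite{Zh1, Zak, YZZ2}.

We deduce Theorem \ref{main} from a description of what goes wrong when a disc is unbounded. Let $\Delta$ be an invariant Siegel disc, and let $\partial\Delta$ be its boundary in $\Ch$. A point $v\in\partial\Delta$ is \textit{tame} if there are a disc $B$ centred at $v$ and $d\in\N$ such that each component of $f^{-1}(B)$ that meets $\Delta$ is mapped properly onto $B$, with degree at most $d$. Otherwise $v$ is \textit{wild}. Regular values are tame, and so are isolated singular values over which $f$ has bounded criticality. We call $\Delta$ \textit{thin} at $a\in\partial\Delta$ if, in the spherical metric,
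\[ \frac{\dist(z,\partial\Delta)}{\dist(z,a)}\to0\quad\text{as } z\to a,\ z\in\Delta, \]
and \textit{thick} at $a$ otherwise.

\begin{theorem}
\label{dichotomy}
Let $f$ be a transcendental entire or meromorphic function with an invariant Siegel disc $\Delta$ of bounded type. Suppose that every singular value in $\partial\Delta$ is an isolated point of $S(f)$. Then exactly one of the following holds:
\begin{enumerate}[(a)]
\item $\Delta$ is a bounded quasidisc, $\partial\Delta$ contains a critical point, and every point of $\partial\Delta$ is tame;
\item $\Delta$ is unbounded, and $\partial\Delta$ contains a wild singular value $a\in\C$ such that the orbit of $a$ is infinite and $\Delta$ is thick at $a$.
\end{enumerate}
\end{theorem}

Theorem \ref{main} supplies the hypothesis that had to be assumed in \cite{YZZ1}. Combining it with that paper and with \cite{Osb} gives the next result, in which $P(f)$ is the closure in $\C$ of the union of the orbits of the finite singular values.

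\begin{theorem}
\label{web}
Let $f\in\mathcal B$ have a Siegel disc and no finite asymptotic values. Suppose that
\begin{enumerate}[(1)]
\item all Siegel discs of $f$ are of bounded type;
\item $J(f)$ contains only finitely many critical values, $P(f)\cap F(f)$ is compact, and only finitely many points of $P(f)\cap J(f)$ lie outside the boundaries of the Siegel discs;
\item there is a uniform bound on the local degrees of $f$ and on the number of critical points in a Fatou component.
\end{enumerate}
Then $J(f)$ is locally connected, and is a \sw\ whose loops can be taken to be Jordan curves.
\end{theorem}

Like \cite{Zak, Zh2}, we seek uniform bounds for the invariant curves inside $\Delta$, but we use no surgery. Our tools are the Quasi-Additivity Law and the Covering Lemma of Kahn and Lyubich \cite{KL}. The scheme of spreading a degenerate arc around the curve with these tools is due to Dudko and Lyubich \cite{DL}, for quadratic polynomials, and was used by Lim \cite{Lim} for Herman rings; see also \cite{DLZ}. The choice of a smallest arc in Lemma \ref{good} comes from the Herman--\'Swi\k{a}tek theory of circle maps \cite{Swi}.

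In our setting the degree is infinite and the invariant curves might leave every compact set. We therefore work only below a threshold scale, at which all arcs are small compared with their distance from the wild points. Below this scale we prove a bound that does not depend on the threshold. Thinness then prevents the threshold from tending to zero, and this gives boundedness.

The paper is arranged as follows. Section \ref{prelim} contains notation and the results we quote. In Section \ref{pull} we state a general theorem on holomorphic maps and develop the estimates needed for it, and in Section \ref{general proof} we prove it. Theorems \ref{main}, \ref{dichotomy} and \ref{web} are deduced in Section \ref{deduce}, and Section \ref{examples} gives examples.

\section{Preliminaries}
\label{prelim}

We write $B(a,r)$ for the open disc with centre $a$ and radius $r$, and $\D=B(0,1)$. Hyperbolic metrics have curvature $-1$, and $\omega$ denotes harmonic measure. Standard facts on moduli, harmonic measure and quasiconformal maps are taken from \cite{GM, LV}.

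Let $A$ be a compact subset of an open set $V\subset\Ch$. A continuous Sobolev function $u:V\to[0,1]$ is \textit{admissible} for $(A,V)$ if it has compact support and $u=1$ on $A$. The \textit{capacity} $\capa(A,V)$ is the infimum of $\Dir(u)=\int|\nabla u|^2$ over all admissible $u$. It equals the modulus of the family of curves joining $A$ to the complement of $V$. It is increasing and subadditive in $A$, and decreasing in $V$. We also use the inequalities
\[ \Dir(\min\{u_1,u_2\})\le\Dir(u_1)+\Dir(u_2),\qquad \Dir(u\circ g)\le Qm\,\Dir(u), \]
where $g$ is $Q$-quasiregular and takes each value at most $m$ times.

The next two lemmas are special cases of results stated in the introduction of \cite{KL}. They appear there for Jordan domains. The versions for arcs follow on thickening the arcs, shrinking the surrounding domains and passing to the limit, because the thresholds depend only on the numbers indicated.

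\begin{lemma}[Quasi-Additivity Law \cite{KL}]
\label{QA}
For each $N\in\N$ there exists $Y_0$ with the following property. Let $A_1,\ldots,A_N$ be disjoint compact Jordan arcs in a simply connected hyperbolic domain $V$, and put
\[ X=\capa\Big(\bigcup_jA_j,V\Big),\quad Y=\sum_j\capa(A_j,V),\quad Z=\sum_j\capa\Big(A_j,V\setminus\bigcup_{i\ne j}A_i\Big). \]
If $Y>Y_0$, then $Y^2\le2XZ$.
\end{lemma}

\begin{lemma}[Covering Lemma \cite{KL}]
\label{CL}
For each $\gamma\in(0,1]$ and $m\in\N$ there exists $w_0$ with the following property. Let $G$ be a Blaschke product of degree at most $m$ that is injective on a simply connected domain $H\subset\D$, and let $A\subset H$ be a compact Jordan arc. If $\capa(A,\D)>\max\{w_0,\gamma\capa(A,H)\}$, then
\[ \capa(G(A),\D)\ge\tfrac12\gamma\capa(A,\D). \]
\end{lemma}

We also quote three dynamical results. The last two are needed only for Theorem \ref{web} and its application in Example \ref{cosine}.

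\begin{lemma}\cite{GS}
\label{GSlemma}
If a Siegel disc of bounded type is compactly contained in the domain of a holomorphic function, then its boundary contains a critical point.
\end{lemma}

\begin{lemma}\cite[Theorem 1.1]{YZZ1}
\label{YZZlemma}
Let $f$ satisfy the hypotheses of Theorem \ref{web}, and suppose also that the boundary of every Siegel disc is a quasicircle contained in $\C$. Then $J(f)$ is locally connected.
\end{lemma}

\begin{lemma}\cite[Theorems 1.1 and 1.4]{Osb}
\label{Osblemma}
A locally connected Julia set of a \tef\ is a \sw, and its loops can be chosen to be Jordan curves.
\end{lemma}

If $\theta$ is of bounded type, then there exists $\kappa\in(0,1/2]$ such that $\dist(q\theta,\mathbb Z)\ge\kappa/q$ for all $q\in\N$. We use this only through the following lemma.

\begin{lemma}
\label{rotation}
Let $I\subset\mathbb R/\mathbb Z$ be an arc of length $s$, and let $x\in\mathbb R/\mathbb Z$.
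\begin{enumerate}[(a)]
\item At most $1+ks/\kappa$ of the points $x+i\theta$, $1\le i\le k$, lie in $I$.
\item There exists $i$ with $0\le i\le3/(\kappa s)$ and $x+i\theta\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The points in (a) are at least $\kappa/k$ apart. For (b), put $k=\lceil3/(\kappa s)\rceil$ and choose coprime $p,q$ with $1\le q\le k$ and $|q\theta-p|<1/k$. Then $q>\kappa k\ge3/s$, and $i\theta$ is within $1/q$ of $ip/q$ for $0\le i<q$.
\end{proof}

Finally, let $f$ be a transcendental entire or meromorphic function and let $B$ be a disc with $B\cap S(f)\subset\{v\}$. Recall that each component of $f^{-1}(B)$ is then simply connected. On it, $f$ is either conformally equivalent to $z\mapsto z^m$ on $\D$, or is a universal covering of $B\setminus\{v\}$. In the latter case $v$ is an asymptotic value.

\section{Pulling back along invariant curves}
\label{pull}

The definitions in Section \ref{intro} make sense for any holomorphic map, and we prove the following general result.

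\begin{theorem}
\label{general}
Let $U\subset\Ch$ be a domain and let $f:U\to\Ch$ be holomorphic. Let $\psi:\D\to\Delta\subset U$ be a conformal map with $f(\psi(\zeta))=\psi(e^{2\pi i\theta}\zeta)$, where $\theta$ is of bounded type. Suppose that
\begin{enumerate}[(1)]
\item every point of $S(f)\cap\partial\Delta$ is isolated in $S(f)$, and
\item $\Delta$ is thin at every wild point of $\partial\Delta$.
\end{enumerate}
Then there are no wild points, $\Delta$ is a quasidisc, and $\overline\Delta\subset U$.
\end{theorem}

These hypotheses are in force until the end of Section \ref{general proof}. After a M\"obius conjugacy, we may assume that $\psi(0)=\infty$ and that $\partial\Delta$ has Euclidean diameter $1$. Distances in this section and the next are Euclidean. For $r<1$ close to $1$, put
\[ \Delta_r=\psi(B(0,r)),\qquad\Gamma=\Gamma_r=\partial\Delta_r,\qquad E=E_r=\Ch\setminus\overline{\Delta_r}. \]
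Then $E$ is a bounded Jordan domain containing $\partial\Delta$, so $\diam\Gamma\ge1$. The \textit{length} $|I|$ of an arc $I\subset\Gamma$ is its angular measure in the coordinate $\psi^{-1}$, normalised so that $|\Gamma|=1$. Thus $f$ acts on $\Gamma$ as a rotation. We write $\varphi$ for the inverse of $f|_{\overline{\Delta_r}}$.

For a closed arc $I$ and $\lambda>1$ with $\lambda|I|<1$, let $\lambda I$ be the open arc with the same midpoint and length $\lambda|I|$. For an open arc $T$, put $\Omega(T)=\Ch\setminus(\Gamma\setminus T)$, which is simply connected. The quantities we shall estimate are
\[ W_\lambda(I)=\capa(I,\Omega(\lambda I)). \]

By (1), $S(f)\cap\partial\Delta$ is finite and $S(f)\setminus\partial\Delta$ is compact. Let $\mathcal A$ be the finite set of wild points, and put $\rho(w)=\min\{1,\dist(w,\mathcal A)\}$, with $\rho=1$ if $\mathcal A=\emptyset$. There are $n,d\in\N$ and $\delta_0\in(0,1/10)$, independent of $r$, such that the following hold for all $r$ close to $1$.

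\begin{enumerate}[(S1)]
\item $S(f)\cap\overline E$ is covered by non-empty sets $X_1,\ldots,X_n\subset E$, each of hyperbolic diameter at most $1$ in $E$.
\item Let $w\in\Gamma$, let $V\subset B(w,\delta_0\rho(w))$ be a simply connected domain, and let $V'$ be a component of $f^{-1}(V)$ that meets $\Delta$. Then $f:V'\to V$ is conformally equivalent to $z\mapsto z^m$ on $\D$, for some $m\le d$.
\end{enumerate}

For (S1), note that the singular values in $\Delta$ lie in $\Delta_r$, those in $\partial\Delta$ can be covered by singletons, and the rest can be covered by finitely many discs that are small compared with their distance from $\overline\Delta$. For (S2), take $\delta_0$ small. Then $B(w,\delta_0\rho(w))$ either contains no singular value, or contains a single one, which is tame, and lies in the disc given by the definition of tameness.

Call a closed arc $I$ \textit{small} if $\diam I\le\frac12\delta_0\rho(w)$ for all $w\in I$. Let $\ell=\ell(r)$ be the largest number in $(0,1/4]$ such that all closed arcs of length at most $\ell$ are small, and define
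\[ K=K(r)=\sup\{W_3(I):3|I|\le\ell\}. \]
This is finite, because $\zeta\mapsto\psi(r\zeta)$ extends from $\overline\D$ to a quasiconformal map of the sphere. We shall bound $K$ independently of $r$. From now on, \textit{for large} $K$ means that $K$ exceeds a threshold depending only on $\kappa,n,d$ and the numerical parameters of the statement in question, and not on $r$ or on any arc.

If $|I|\le\ell$, put $D(I)=B(w,\delta_0\rho(w))$, where $w$ is the midpoint of $I$. Since $2\pi/\log2<10$, there is an admissible function $\chi_I$ for $(I,D(I))$ with $\Dir(\chi_I)\le10$. Now let $T\supset I$ be an open arc with $|T|\le\ell$. Then $T\subset D(I)$, so $\Gamma\setminus T$ is not contained in $D(I)$. Hence
\begin{equation}
\label{sc}
\parbox{0.8\textwidth}{if $V\subset\Omega(T)$ is a simply connected domain, then all components of $V\cap D(I)$ are simply connected,}
\end{equation}
because the complements of $V$ and $D(I)$ are connected and meet.

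\begin{lemma}
\label{step}
If $\lambda\ge3$ and $\lambda|I|\le\ell$, then $W_\lambda(I)\le d\,(W_\lambda(f(I))+10)$.
\end{lemma}

\begin{proof}
Let $u$ be admissible for $(f(I),\Omega(\lambda f(I)))$. Consider $\min\{u,\chi_{f(I)}\}\circ f$ on the component of $f^{-1}(D(f(I)))$ containing $I$, extended by zero. By (S2), this function is admissible for $(I,\Omega(\lambda I))$, and its Dirichlet integral is at most $d(\Dir(u)+10)$.
\end{proof}

We can afford the factor $d$ only a bounded number of times. Most steps are much better, because the singular values are nearly invisible from the arc. For an open arc $T$, put $\omega_T(z)=\omega(z,T,E)$ for $z\in E$. We often identify $E$ conformally with the strip $\{0<\im z<1\}$ so that $T$ is the upper edge, and then $\omega_T=\im z$. For $0\le a<1$, define the simply connected domain
\[ L(T,a)=\Delta_r\cup T\cup\{z\in E:\omega_T(z)>a\}. \]
Compressing the strip affinely gives a $1/(1-a)$-quasiconformal map from $\Omega(T)$ onto $L(T,a)$ that fixes $\Delta_r\cup T$ pointwise. In particular,
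\begin{equation}
\label{half}
\capa(I,L(3I,1/2))\le2W_3(I).
\end{equation}

Choose $a_j\in X_j$ and define a measure on $\Gamma$, of mass $3n$, by
\[ \nu=3\sum_{j=1}^n\omega(a_j,\cdot,E). \]
By Harnack's inequality, $\omega_T\le\nu(T)$ on $S(f)\cap E$. By Lemma \ref{rotation}(a),
\begin{equation}
\label{sum}
\sum_{i=1}^k\nu(\lambda f^i(I))\le\Sigma(t,\lambda):=3n(1+t\lambda/\kappa)\quad\text{if } k\le t/|I|.
\end{equation}

\begin{lemma}
\label{lens}
Let $T$ be an open arc and put $T'=\varphi(T)$.
\begin{enumerate}[(a)]
\item If $a=\nu(T)<1$, then $\varphi$ extends from $\Delta_r\cup T$ to a conformal map $L(T,a)\to\Omega(T')$, and $\omega_{T'}(\varphi(z))\ge\omega_T(z)-a$ for $z\in L(T,a)\cap E$.
\item There are $\eta_0\in(0,1/8)$ and $C_0>0$, depending only on $n$, with the following property. If $\nu(T)\le\eta_0$, then there is a $(1+C_0\nu(T)^2)$-quasiconformal embedding $\Phi_T:\Omega(T)\to\Omega(T')$ that equals $\varphi$ on $L(T,1/4)$.
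\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $T\cup\{\omega_T>a\}$ is simply connected and contains no singular value, so $\varphi$ continues across $T$ to this set. The extension is injective, being a right inverse of $f$. It maps points of $E$ into $E$, since $f(\overline{\Delta_r})=\overline{\Delta_r}$. The inequality follows from the maximum principle for bounded harmonic functions on $\{\omega_T>a\}$.

(b) We work in the strip. Put $b=\nu(T)$, $\beta=8nb$ and $x_j=\operatorname{Re}a_j$. We have $\im a_j\le b/3$, and $X_j$ has hyperbolic diameter at most $1$ in the upper half-plane. Hence $X_j\subset\overline{B(x_j,b)}$. Define
\[ h(z)=-\frac{\beta^2}{2n}\sum_{j=1}^n\frac1{z-x_j+i\beta}. \]
In the strip, each term has positive imaginary part, $|h|\le\beta/2$ and $|h'|\le1/2$. If $|z+h(z)-x_j|\le b$, then $|z-x_j+i\beta|\le2\beta$, and so $\im h(z)\ge\beta/(8n)=b$. This gives $\im(z+h(z))>b$, which is a contradiction. Thus $z+h(z)$ omits every $X_j$.

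Fix a smooth function $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1/8]$ and to $0$ on $[1/4,\infty)$, and put
\[ \sigma(z)=z+\chi(\im z)h(z). \]
For $\im z\ge1/8$, both $h$ and $h'$ are $O(\beta^2)$. So, if $\eta_0$ is small, then $\sigma-\mathrm{id}$ is $\frac12$-Lipschitz, and $\sigma$ is a $(1+C_0b^2)$-quasiconformal embedding of the strip into itself. Its image omits every $X_j$, since $\im\sigma(z)\ge\im z>b$ when $\im z\ge1/8$.

Extend $\sigma$ by the identity on $\Delta_r\cup T$. As in (a), $\varphi$ continues to a conformal map $\sigma(\Omega(T))\to\Omega(T')$, and we take $\Phi_T=\varphi\circ\sigma$.
\end{proof}

The next lemma is the main step. What matters is that the constant in its conclusion does not depend on $\lambda$.

\begin{lemma}
\label{block}
Let $t\ge1$, $\lambda\ge3$ and $\delta\in(0,1]$. The following holds for large $K$. Suppose that $\lambda|I|\le\ell$, that $1\le k\le t/|I|$, and that the arcs $I_i=f^i(I)$ satisfy
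\[ \sum_{i=1}^k\nu(3I_i)\le\frac14. \]
If $W_\lambda(I)>\delta K$, then $W_\lambda(I_k)\ge\delta^2K/54$.
\end{lemma}

\begin{proof}
Write $T_i=\lambda I_i$, $D_i=D(I_i)$ and $\chi_i=\chi_{I_i}$. Put $\Sigma=\Sigma(t,\lambda)$ and $\eta=\min\{\eta_0,\log2/(C_0\Sigma)\}$. Call $i\in\{1,\ldots,k\}$ \textit{exceptional} if $\nu(T_i)>\eta$. By (\ref{sum}), there are at most $N_0=\lceil\Sigma/\eta\rceil$ exceptional indices, and
\begin{equation}
\label{dil}
\prod_{i\text{ not exceptional}}(1+C_0\nu(T_i)^2)\le e^{C_0\eta\Sigma}\le2.
\end{equation}

We first construct a neighbourhood of $I_k$ that pulls back conformally. By repeated use of Lemma \ref{lens}(a), for $0\le i\le k$ the map $\varphi^{k-i}$ extends conformally to $L=L(3I_k,1/2)$, with image in $L(3I_i,1/4)$, and hence in $L(T_i,1/4)$. Let $H_k$ be the component containing $I_k$ of
\[ \{w\in L:\varphi^{k-i}(w)\in D_i\text{ for all exceptional }i\}, \]
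and put $H_i=\varphi^{k-i}(H_k)$. By (\ref{sc}), $H_k$ is simply connected. Take the minimum of an admissible function for $(I_k,L)$ and the functions $\chi_i\circ\varphi^{k-i}$ with $i$ exceptional. Using (\ref{half}), we obtain
\begin{equation}
\label{collar}
\capa(I_k,H_k)\le2K+10N_0.
\end{equation}

Next we construct, by downward induction on $i=k,\ldots,0$,
\begin{itemize}
\item simply connected domains $V_i$ with $H_i\subset V_i\subset\Omega(T_i)$,
\item quasiconformal embeddings $e_i:V_i\to\D$, and
\item for $i\ge1$, maps $\pi_i:V_{i-1}\to V_i$ and Blaschke products $b_i$ such that $\pi_i=f$ on $H_{i-1}$ and $b_i\circ e_{i-1}=e_i\circ\pi_i$.
\end{itemize}
Let $V_k=\Omega(T_k)$, and let $e_k$ be a conformal map of $V_k$ onto $\D$.

If $i$ is not exceptional, put
\[ V_{i-1}=\Phi_{T_i}(V_i),\quad\pi_i=\Phi_{T_i}^{-1},\quad b_i=\mathrm{id},\quad e_{i-1}=e_i\circ\pi_i. \]
The required properties hold because $\Phi_{T_i}=\varphi$ on $H_i$.

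If $i$ is exceptional, let $V_i'$ be the component of $V_i\cap D_i$ containing $H_i$. It is simply connected by (\ref{sc}). Let $V_{i-1}$ be the component of $f^{-1}(V_i')$ containing $H_{i-1}$, and let $\pi_i=f$. Then $V_{i-1}\subset\Omega(T_{i-1})$, since $f(\Gamma\setminus T_{i-1})=\Gamma\setminus T_i$. By (S2), $f:V_{i-1}\to V_i'$ is a covering of some degree $m\le d$, totally branched over a point $v\in V_i'$ (any point, if $m=1$). Let $b_i$ be a Blaschke product of degree $m$ that is totally branched over $e_i(v)$. Then $e_i$ lifts to a homeomorphism
\[ e_{i-1}:V_{i-1}\to b_i^{-1}(e_i(V_i')) \]
with $b_i\circ e_{i-1}=e_i\circ f$, and lifting does not increase the dilatation.

Put $p_i=\pi_i\circ\cdots\circ\pi_1$ and $G=b_k\circ\cdots\circ b_1$. By (\ref{dil}), $e_0$ is $2$-quasiconformal and each $p_i$ is $2$-quasiregular. Each $p_i$ takes every value at most $d^{N_0}$ times, and $\deg G\le d^{N_0}$. Also $G\circ e_0=e_k\circ p_k$, so $G$ maps $H=e_0(H_0)$ conformally onto $e_k(H_k)$, and maps $A=e_0(I)$ onto $e_k(I_k)$. Therefore
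\begin{equation}
\label{caps}
\capa(A,H)=\capa(I_k,H_k),\qquad\capa(G(A),\D)=W_\lambda(I_k).
\end{equation}

We claim that
\begin{equation}
\label{cut}
W_\lambda(I)\le\capa(I,V_0)\le2\capa(A,\D)+20N_0d^{N_0}.
\end{equation}
To prove this, we show that a set $Z\subset V_j$ is relatively compact in $V_j$ provided that $e_j(Z)$ is relatively compact in $\D$ and $\pi_i\circ\cdots\circ\pi_{j+1}(Z)$ is relatively compact in $D_i$ for each exceptional $i>j$. This is clear for $j=k$, and it passes from $j$ to $j-1$ when $j$ is not exceptional. Suppose that $j$ is exceptional and that $Z\subset V_{j-1}$ satisfies the conditions. Then $f(Z)$ is relatively compact in $D_j$ and, by induction, in $V_j$. Hence it is relatively compact in $V_j'$, and the assertion follows because $f:V_{j-1}\to V_j'$ is proper.

Consequently, if $u$ is admissible for $(A,\D)$, then the minimum of $u\circ e_0$ and the functions $\chi_i\circ p_i$, with $i$ exceptional, is admissible for $(I,V_0)$. Its Dirichlet integral is at most $2\Dir(u)+20N_0d^{N_0}$, and (\ref{cut}) follows.

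For large $K$, we deduce from (\ref{collar}), (\ref{caps}) and (\ref{cut}) that $\capa(A,\D)>\delta K/3$ and $\capa(A,H)<3K$. Lemma \ref{CL}, with $\gamma=\delta/9$, now gives $W_\lambda(I_k)\ge\delta^2K/54$.
\end{proof}

\begin{lemma}
\label{spread}
For $t\ge1$ and $\delta\in(0,1]$, there exists $\eps(t,\delta)>0$ such that, for each $\lambda\ge3$, the following holds for large $K$. If $\lambda|I|\le\ell$ and $W_\lambda(I)>\delta K$, then
\[ W_\lambda(f^k(I))>\eps(t,\delta)K\quad\text{for }0\le k\le t/|I|. \]
\end{lemma}

\begin{proof}
Give $i\in\{1,\ldots,k\}$ the weight $\nu(3f^i(I))$. Working from the left, split $\{1,\ldots,k\}$ into consecutive groups. Each group is either a single index of weight greater than $1/4$, or is as long as possible subject to having total weight at most $1/4$. Two successive groups have total weight greater than $1/4$. So, by (\ref{sum}), there are at most $8\Sigma(t,3)+1$ groups, and this bound does not depend on $\lambda$.

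Apply Lemma \ref{step} to groups of the first kind and Lemma \ref{block} to those of the second. For large $K$, passing through a group turns a lower bound $\delta'K$ for $W_\lambda$ into the lower bound $(\delta')^2K/(60d)$. Iterating this a bounded number of times gives the result.
\end{proof}

\section{Proof of Theorem \ref{general}}
\label{general proof}

We first show that no arc can be joined to distant parts of $\Gamma$ by a curve family of modulus comparable to $K$.

\begin{lemma}
\label{far}
For each $\delta\in(0,1]$ there is an integer $\lambda\ge3$ such that, for large $K$, we have $W_\lambda(I)\le\delta K$ whenever $\lambda|I|\le\ell$.
\end{lemma}

\begin{proof}
Let $\eps=\eps(3/\kappa,\delta)$ be as in Lemma \ref{spread}. Choose an integer $N>2/\eps^2$ and put $\lambda=20N$. Suppose that $s=|I|\le\ell/\lambda$ and that $W_\lambda(I)>\delta K$.

Take a closed arc $Q$ of length $5Ns$, and divide it into $N$ arcs of length $5s$. By Lemma \ref{rotation}(b), the middle fifth of the $j$th arc contains the midpoint of an arc $A_j=f^{k_j}(I)$ with $0\le k_j\le3/(\kappa s)$. The arcs $3A_j$ are disjoint and lie in $Q$. Also $3Q\subset\lambda A_j$ for each $j$, and $3|Q|\le\ell$.

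Define $X,Y,Z$ as in Lemma \ref{QA}, with $V=\Omega(3Q)$. Then
\[ X\le W_3(Q)\le K,\qquad Z\le\sum_jW_3(A_j)\le NK, \]
whereas Lemma \ref{spread} gives $Y\ge\sum_jW_\lambda(A_j)>N\eps K$. For large $K$, Lemma \ref{QA} yields $N^2\eps^2K^2<2NK^2$, contrary to the choice of $N$.
\end{proof}

Next, we find one good arc of each length.

\begin{lemma}
\label{good}
Let $\eps\in(0,1]$. For large $K$, and for every $s\in(0,\ell/12]$, there is a closed arc $M$ of length $s$ with $W_{12}(M)\le\eps K$.
\end{lemma}

\begin{proof}
Take $\lambda$ from Lemma \ref{far} with $\delta=\eps/3$. Let $\mu$ be harmonic measure in $E$ from some fixed point. Among the closed arcs of length $3s$, let $M_0$ have the least $\mu$-measure, and let $M$ be its middle third.

The two arcs $M_+$ and $M_-$ of length $3s$ adjacent to $M_0$ have measure at least $\mu(M_0)$. Divide each of them into $3\lambda$ closed arcs of length $s/\lambda$. Let $I_\pm\subset M_\pm$ be the piece nearest to $M_0$ among those with measure at least $\mu(M_0)/(3\lambda)$. Let $P$ be the component of $\Gamma\setminus(I_+\cup I_-)$ containing $M$, and let $P'$ be the other component. Then
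\[ \mu(P)\le3\mu(M_0)\le9\lambda\,\mu(I_\pm),\qquad|P|\le9s=9\lambda|I_\pm|. \]
Map $E$ and $\Delta_r$ conformally to the unit disc. These inequalities show that, in each of the two domains, the family of curves joining $P$ to $P'$ has modulus at most a constant $C(\lambda)$.

We have $M\subset P$, $\Gamma\setminus12M\subset P'$ and $M\cap\lambda I_\pm=\emptyset$. So a curve from $M$ to $\Gamma\setminus12M$ that meets $I_\pm$ has a subcurve joining $I_\pm$ to $\Gamma\setminus\lambda I_\pm$. One that meets neither $I_+$ nor $I_-$ has a subcurve joining $P$ to $P'$ within $E$ or within $\Delta_r$. By subadditivity of the modulus,
\[ W_{12}(M)\le W_\lambda(I_+)+W_\lambda(I_-)+2C(\lambda)\le\tfrac23\eps K+2C(\lambda), \]
and this is at most $\eps K$ for large $K$.
\end{proof}

\begin{proposition}
\label{bound}
There exists $K_0$, depending only on $\kappa$, $n$ and $d$, such that $K(r)\le K_0$ for all $r$ close to $1$.
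\end{proposition}

\begin{proof}
Let $\eps=\eps(6/\kappa,1/120)$, which we may take to be at most $1$. Suppose that $K$ is large enough for Lemma \ref{good} to hold with this $\eps$, and for Lemma \ref{spread} to hold with $t=6/\kappa$, $\delta=1/120$ and $\lambda=12$.

Let $Q$ be any closed arc with $3|Q|\le\ell$. Put $s=|Q|/30$ and take $M$ from Lemma \ref{good}. Divide $Q$ into $60$ closed arcs of length $s/2$, and let $Q'$ be one of these. By Lemma \ref{rotation}(b), $f^k(Q')\subset M$ for some $k\le6/(\kappa s)$. The arc $I=\varphi^k(M)$ contains $Q'$, and $12I\subset3Q$. Since $W_{12}(M)\le\eps K$, Lemma \ref{spread} gives
\[ \capa(Q',\Omega(3Q))\le W_{12}(I)\le K/120. \]
Summing over $Q'$, we obtain $W_3(Q)\le K/2$. As $Q$ was arbitrary, $K\le K/2$, which is impossible since $0<K<\infty$.
\end{proof}

So far, the threshold $\ell(r)$ could tend to zero as $r\to1$. We now use thinness to rule this out.

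\begin{proof}[Proof of Theorem \ref{general}]
Let $I$ be a closed arc with $3|I|\le\ell$ and midpoint $\psi(r\zeta)$, and put $w_I=\psi(r(1-|I|)\zeta)$. We claim that there exists $C_1$, independent of $r$ and $I$, such that
\begin{equation}
\label{john}
I\subset B(w_I,C_1\dist(w_I,\partial\Delta)).
\end{equation}
Seen from $w_I$ in $\Delta_r$, both $I$ and $\Gamma\setminus3I$ have harmonic measure at least a positive absolute constant. By Beurling's projection theorem, both sets meet $B(w_I,C\dist(w_I,\Gamma))$ for an absolute constant $C$. Also $\dist(w_I,\Gamma)\le\dist(w_I,\partial\Delta)$. On the other hand, $W_3(I)\le K_0$ and $\diam I\le\diam(\Gamma\setminus3I)$. So Teichm\"uller's modulus estimate gives $\diam I\le C(K_0)\dist(I,\Gamma\setminus3I)$. This proves (\ref{john}).

By hypothesis (2) and the compactness of $\partial\Delta$,
\begin{equation}
\label{thin}
\dist(w,\partial\Delta)=o(\rho(w))\quad\text{as }w\to\partial\Delta,\ w\in\Delta.
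\end{equation}
Suppose that $\ell(r)\to0$ along a sequence $r\to1$. Then, for these $r$, there is eventually an arc $Q$ of length $2\ell$ that is not small. Divide it into six arcs $I$ of length $\ell/3$. The corresponding points $w_I$ tend to $\partial\Delta$. Since $\rho$ is $1$-Lipschitz, (\ref{john}) and (\ref{thin}) show that $\diam I=o(\rho(w_I))$ and that $\rho=(1+o(1))\rho(w_I)$ on $I$. The six arcs are consecutive, so $\diam Q=o(\min_Q\rho)$. Thus $Q$ is small, a contradiction. Hence there exists $\ell_0>0$ with $\ell(r)\ge\ell_0$ for all $r$ close to $1$.

It follows that $\Gamma_r$ is the union of a bounded number of small arcs, and on each of these $\rho$ varies by a factor of at most $2$. The maximum of $\rho$ on $\Gamma_r$ is bounded below, since $\Gamma_r$ is connected, $\diam\Gamma_r\ge1$ and $\mathcal A$ is finite. So $\rho$ is bounded below on $\Gamma_r$, uniformly as $r\to1$. Every point of $\partial\Delta$ is a limit of points on these curves, and therefore $\mathcal A=\emptyset$.

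By Proposition \ref{bound} and subadditivity, there exists $K_1$, independent of $r$, such that $W_3(I)\le K_1$ whenever $|I|\le1/9$. Let $\phi_r:\Ch\setminus\overline\D\to E_r$ be the conformal map for which the circle homeomorphism $h_r(\zeta)=\phi_r^{-1}(\psi(r\zeta))$ fixes the cube roots of unity. We regard arcs of $\Gamma$ as arcs of the unit circle by means of $\psi(r\,\cdot)$. If $|I|\le1/9$, then $\Gamma\setminus3I$ contains a whole arc between two cube roots of unity, so its image under $h_r$ has at least one third of the total length. The family of curves in $E$ joining $I$ to $\Gamma\setminus3I$ has modulus at most $K_1$. Hence the image under $h_r$ of each component of $3I\setminus I$ is at least $c(K_1)>0$ times as long as $h_r(I)$.

The maps $h_r$ are therefore uniformly quasisymmetric. By the Beurling--Ahlfors theorem, the maps $\psi(r\,\cdot)$ extend from $\overline\D$ to uniformly quasiconformal homeomorphisms of $\Ch$. These converge to $\psi$ on $\D$ as $r\to1$, so a subsequence converges to a quasiconformal extension of $\psi$. Thus $\Delta$ is a quasidisc.

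Finally, let $|\zeta|=1$. The point $v=\psi(e^{2\pi i\theta}\zeta)$ is tame, with an associated disc $B$. For $x<1$ close to $1$, the points $\psi(x\zeta)$ lie in a single component of $f^{-1}(B)$, which is mapped properly onto $B$. Their images tend to $v$, so they stay in a compact subset of this component. Hence $\psi(\zeta)\in U$.
\end{proof}

\section{Proof of Theorems \ref{main}, \ref{dichotomy} and \ref{web}}
\label{deduce}

For a \tef, $\infty$ is a logarithmic singular value, so Theorem \ref{general} is of use only if $\Delta$ is known to be thin there. We now show that this is automatic. The estimate in the first part of the proof is a form of the expansion property of Eremenko and Lyubich \cite{EL}.

\begin{lemma}
\label{thinlemma}
Let $f$ and $\Delta$ be as in Theorem \ref{dichotomy}, and let $a\in\partial\Delta$. If $a=\infty$, or if the orbit of $a$ is finite, then $\Delta$ is thin at $a$. Here an orbit that reaches $\infty$ counts as finite.
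\end{lemma}

\begin{proof}
We may assume that the centre of $\Delta$ is $0$. Write $\lambda_V$ for the hyperbolic density of a simply connected domain $V\subsetneq\C$, so that
\[ \frac1{2\dist(z,\partial V)}\le\lambda_V(z)\le\frac2{\dist(z,\partial V)}. \]
Put $\tau_a(z)=|z-a|\lambda_\Delta(z)$ for $a\in\C$, and $\tau_\infty(z)=|z|\lambda_\Delta(z)$. Then $\Delta$ is thin at $a$ if and only if $\tau_a(z)\to\infty$ as $z\to a$.

First let $a=\infty$, and let $z_j\to\infty$ in $\Delta$. Passing to a subsequence, we may assume that $f(z_j)\to v\in\partial\Delta$. Choose a M\"obius map $M$ with $M(v)=0$ and with its pole in $\partial\Delta$. After multiplying $M$ by a large constant, the disc $B=M^{-1}(\D)$ omits $0$ and contains no singular value other than, possibly, $v$. Put $g=M\circ f$ and $L_j=\log(1/|g(z_j)|)$, so that $L_j\to\infty$.

For large $j$, let $U_j$ be the component of $f^{-1}(B)$ containing $z_j$. It is simply connected and omits $0$. The map $g:U_j\to\D$ is equivalent to a power $z^m$ or to the exponential map on the left half-plane. Accordingly, $\lambda_{U_j}(z_j)$ equals $|g'(z_j)/g(z_j)|$ divided by $m\sinh(L_j/m)$ or by $L_j$. In both cases,
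\[ \frac1{2|z_j|}\le\lambda_{U_j}(z_j)\le\frac1{L_j}\left|\frac{g'(z_j)}{g(z_j)}\right|. \]
Also, $g$ maps $\Delta$ conformally onto $M(\Delta)\subset\C\setminus\{0\}$, so $\lambda_\Delta\ge\frac12|g'/g|$. Hence $\tau_\infty(z_j)\ge L_j/4\to\infty$, as required.

Now let $a\in\C$, and let $m$ be the local degree of $f$ at $a$. Since $f$ is a hyperbolic isometry of $\Delta$, we have $\tau_a(z)\sim m\,\tau_{f(a)}(f(z))$ as $z\to a$. So thinness at $f(a)$ implies thinness at $a$, and it remains to consider a periodic point $a\in\C$. Let $q$ be its period and $\xi$ its multiplier. Since $a\in J(f)$, we have $|\xi|\ge1$.

If $|\xi|>1$, let $u$ be a linearising coordinate at $a$. The function $|u/u'|\lambda_\Delta$ is invariant under $f^q$ near $a$, and is asymptotic to $\tau_a$. If $z_j\to a$ in $\Delta$, then suitable iterates of $f^q$ take $z_j$ to points $z_j'$ in a fixed compact fundamental annulus for $u$. Each $z_j'$ lies on the same invariant curve as $z_j$, so $z_j'\to\partial\Delta$ and $\lambda_\Delta(z_j')\to\infty$. Hence $\tau_a(z_j)\to\infty$.

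If $|\xi|=1$, suppose that $B(z_j,c|z_j-a|)\subset\Delta$ for some $c>0$ and $z_j\to a$. Choose $k\in\N$ with $|\xi^k-1|<c/4$. For large $j$, we have $|f^{qk}(z_j)-z_j|<\frac12c|z_j-a|$, so the hyperbolic distance from $z_j$ to $f^{qk}(z_j)$ is bounded. This is impossible, because $f^{qk}|_\Delta$ is conjugate to a non-trivial rotation and $z_j\to\partial\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dichotomy}]
Suppose first that $\partial\Delta$ contains no point $a$ of the kind described in (b). By Lemma \ref{thinlemma}, $\Delta$ is thin at every wild point. Theorem \ref{general}, with $U=\C$, shows that there are no wild points and that $\Delta$ is a quasidisc with $\overline\Delta\subset\C$. There are no poles in $\overline\Delta$, since this compact set is invariant. Lemma \ref{GSlemma} gives a critical point in $\partial\Delta$, and so (a) holds.

It remains to check that a bounded Siegel disc has no wild points. If $\Delta$ is bounded and $v\in\partial\Delta$, then $f^{-1}(v)\cap\overline\Delta$ is finite. For a small disc $B$ centred at $v$, the only components of $f^{-1}(B)$ that meet $\Delta$ are neighbourhoods of these finitely many points, and they are mapped properly onto $B$. So $v$ is tame.
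\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Delta$ be a Siegel disc of bounded type and period $p$, and put $g=f^p$. The finite singular values of $g$ lie in $\bigcup_{j<p}f^j(S(f)\cap\C)$, which is the union of a finite set and a compact subset of $F(f)$. Thus every singular value of $g$ in $\partial\Delta$, including $\infty$, is isolated in $S(g)$.

Let $v\in\partial\Delta\cap\C$ have an infinite orbit. Every iterated preimage of $v$ lies in $J(f)$ and has an infinite orbit. Only finitely many of these points are singular values of $f$, and $f$ has bounded criticality over each of them. Hence the local degrees of $g$ over $v$ are bounded. Also $v$ is not an asymptotic value of $g$, since every finite asymptotic value of $g$ is the image of an asymptotic value of $f$ under some $f^j$ with $0\le j<p$. So $v$ is tame.

Therefore case (a) of Theorem \ref{dichotomy} holds for $g$. The statement about critical points of $f$ follows from the chain rule.
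\end{proof}

\begin{proof}[Proof of Theorem \ref{web}]
There are no finite asymptotic values, so $S(f)\cap\C$ is the closure of the set of critical values. By (2), $S(f)\cap F(f)$ is compact and $S(f)\cap J(f)$ is finite. By (3), $f$ has bounded criticality over every point of $\C$. Theorem \ref{main} now shows that every Siegel disc is a bounded quasidisc, and the result follows from Lemmas \ref{YZZlemma} and \ref{Osblemma}.
\end{proof}

\section{Examples}
\label{examples}

We begin with the cosine family, in which one critical orbit is free.

\begin{example}
\label{cosine}
Let $f(z)=a\cos z+b$, where $a\ne0$, and suppose that $f$ has a cycle of Siegel discs of bounded type. Then these discs are bounded quasidiscs, and one of their boundaries contains a critical value. Suppose also that the other critical value has a finite orbit, or is attracted to an attracting cycle, or is eventually mapped into the closure of one of the discs. Then $J(f)$ is a locally connected \sw.
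\end{example}

\begin{proof}
The finite singular values are the critical values $b\pm a$, all critical points are simple, and there are no finite asymptotic values. So the first statement follows from Theorem \ref{main}.

For the second, we check the hypotheses of Theorem \ref{web}. Condition (2) is clear. At most one critical value lies in $F(f)$, and the Fatou components are simply connected \cite{EL}. Hence each of them contains at most one critical point \cite[Proposition 2.9]{BFR}, and (3) holds.

For (1), note that the closed discs of the cycle are pairwise disjoint. Indeed, the return map has only dense orbits on each boundary curve, so two such curves that met would coincide. Let $Z$ be the union of these closed discs and $P(f)\cap J(f)$. Then $Z$ is a finite union of disjoint closed Jordan domains and points, so $\C\setminus Z$ is connected. The boundary of any further Siegel disc would lie in $P(f)\cap J(f)$ \cite[Theorem 7]{Ber}, and so that disc would contain $\C\setminus Z$. This is impossible, because $J(f)$ is unbounded.
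\end{proof}

The next example shows the benefit of allowing asymptotic values with finite orbits. Discs centred at the origin are the subject of \cite{Zak}, and the invariant disc of $e^{1-\lambda}ze^z$ centred at $\lambda-1$ is the subject of \cite{YZZ2}.

\begin{example}
Let $f=Pe^Q$, where $P$ and $Q$ are non-constant polynomials and $P(0)=0$. Then every Siegel disc of $f$ of bounded type is a bounded quasidisc, whatever its centre and period.
\end{example}

\begin{proof}
There are finitely many critical points, and the only finite asymptotic value is the fixed point $0$. So Theorem \ref{main} applies.
\end{proof}

An elliptic function has finitely many singular values, bounded local degrees and no asymptotic values. So Theorem \ref{dichotomy} shows that its invariant Siegel discs of bounded type are bounded quasidiscs too.

Our last example shows that case (b) of Theorem \ref{dichotomy} occurs, and that asymptotic values with infinite orbits cannot be allowed in Theorem \ref{main}. The unboundedness is Herman's result \cite{Her}.

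\begin{example}
Let $f(z)=e^{2\pi i\theta}(e^z-1)$, where $\theta$ is of bounded type. Then the Siegel disc centred at $0$ is unbounded, and it is thick at the asymptotic value $-e^{2\pi i\theta}$. In particular, $J(f)$ is not a \sw.
\end{example}

\begin{proof}
There are no critical points, so case (a) of Theorem \ref{dichotomy} is impossible, and $-e^{2\pi i\theta}$ is the only finite singular value.
\end{proof}

\begin{remark}
We do not know whether a function in $\mathcal S$ with no finite asymptotic values, but with unbounded local degrees, can have an unbounded Siegel disc of bounded type. Nor do we know whether $J(f)$ is a \sw\ in Example \ref{cosine} for every behaviour of the free critical value.
\end{remark}

\end{document}
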